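\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Valid}{\mathsf{Valid}}
\newcommand{\Lab}{\mathsf{Label}}
\newcommand{\Zero}{\mathsf{Zero}}
\newcommand{\law}{\mathrm{law}}
\newcommand{\pub}{\mathrm{pub}}

\begin{document}

\title{Common information in generic groups and the impossibility of multiparty non-interactive key exchange}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two parties can agree on a secret key in one round of simultaneous messages using a cyclic group, three parties can do so using a pairing, and $k+1$ parties using a $k$-linear map. We prove that these numbers are optimal in Shoup's generic model. For every fixed $k$, every non-interactive key exchange for $k+2$ parties in a generic $k$-linear group of prime order is broken by an eavesdropper who makes polynomially many queries. In particular, generic groups give no three-party protocol, and generic pairings give no four-party protocol. The protocol may use the encodings of group elements arbitrarily, hash into the group, rely on a trusted setup, and have imperfect agreement. Such an impossibility was known for three parties in Maurer's model, where group elements have no encodings. Part of the proof is a hypergraph analogue of the principle that mixing properties prevent the extraction of common information.
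\end{abstract}

\section{Introduction}

G\'acs and K\"orner~\cite{gk} discovered that the holders of strongly correlated data may be unable to compute any nontrivial common value without talking to each other. Non-interactive key exchange (NIKE) poses a question of the same kind. Each of $K$ parties publishes one message, all at the same time. With no further communication, they must compute a common key that an observer of the messages cannot guess.

Diffie and Hellman~\cite{dh} solved this problem for two parties using a cyclic group. Joux~\cite{joux} solved it for three parties using a pairing, and Boneh and Silverberg~\cite{bs} observed that a $k$-linear map serves $k+1$ parties. It is a long-standing question whether the same tools can serve one more party. Is there a three-party protocol in a group without a pairing? Is there a four-party protocol based on pairings? The known protocols for more parties with superpolynomial security rely on much stronger tools, such as obfuscation~\cite{bz}.

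\smallskip

The standard way to formalize this question is to treat the group as an oracle and count queries. In Maurer's model~\cite{maurer}, group elements are opaque objects that can only be combined and compared. In Shoup's model~\cite{shoup}, they are represented by random strings, with which an algorithm may do anything. The difference matters for impossibility results, since many ordinary constructions cannot be expressed in Maurer's model, see~\cite{zhandry}.

The closest earlier result is due to Afshar, Couteau, Mahmoody, and Sadeghi~\cite{acms}. They broke every $n$-query three-party protocol in Maurer's model with $O(n^2)$ queries. In Shoup's model they constructed a four-party protocol with quadratic security; see also~\cite{bcs}. Their attack does not cover Shoup's model. To our knowledge, no polynomial attack was known there, either for three parties without a pairing or for four parties with one. The difficulty is that in Shoup's model any two parties share an unlimited supply of secret random bits. They can use these bits as exponents, obtain new shared elements, and repeat. So the key need not be a low-degree function of the secret exponents.

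\smallskip

In this paper we settle the question for every degree $k$ (Theorem~\ref{th:main}). Suppose that $k+2$ parties make $n$ queries each to a generic $k$-linear group and agree with probability $1-\varepsilon$. Then an eavesdropper with $\mathrm{poly}(n/\zeta)$ queries finds the key with probability at least $1-(k+1)\varepsilon-\zeta$. If the parties agree only with inverse polynomial probability, she still succeeds with inverse polynomial probability.

Our proof has a parallel in the work of Caillat-Grenier, Romashchenko, and Zyavgarov~\cite{crz}, which develops an argument of Muchnik~\cite{muchnik}. They show that the mutual information between a polynomial and a point on its graph cannot be extracted. Extraction would produce a dense subgraph of the incidence graph, and a count of common neighbors excludes such a subgraph. One part of our argument resembles this scheme of reasoning. In our setting every party holds both a point (its secret exponents) and polynomials (its queries), and these polynomials are evaluated at the points of the other parties. The argument has three parts.

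\smallskip

\emph{Boxes.} Consider the $K$-partite hypergraph whose edges are the tuples of queries with a common value. If it is dense, it contains many boxes, which are the hypergraph analogue of two vertices with two common neighbors. For $K=k+2$ every box is degenerate: the value at one corner is a signed sum of the values at the other corners (Lemma~\ref{l:box}). The eavesdropper can compute this sum from simulated parties. Thus a group element that all parties are likely to compute is not secret.

\smallskip

\emph{Decision trees.} The parties might still assemble a key from elements that are each known to only some of them. Theorem~\ref{th:trees} rules this out. If several decision trees agree on an unpredictable value, then some single coordinate is read with noticeable probability by every one of them. The proof iterates the heavy-query technique of Impagliazzo and Rudich~\cite{ir} and of Barak and Mahmoody~\cite{bm}.

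\smallskip

\emph{Independence.} Counting boxes requires independent parties. The eavesdropper achieves this by learning the likely strings and the likely algebraic relations behind each message. Learning of this type is familiar from the impossibility of identity-based encryption in generic groups~\cite{prv,zhandry} and of obfuscation in constant-degree graded encodings~\cite{ps}. We give a version that treats the parties separately.

\smallskip

Section~\ref{s:prelim} describes the model. Section~\ref{s:mixing} contains the statements on boxes and decision trees, and Section~\ref{s:learn} the learning procedure. Section~\ref{s:attack} combines them into the attack. Two routine simulation lemmas are proved in the appendices.

\subsection{Notation}

\begin{itemize}
\item $\F_p$ is the field with $p$ elements, where $p$ is prime.
\item $\law(U)$ and $\law(U|V)$ are the distribution and the conditional distribution of $U$, and $d(\cdot,\cdot)$ is the total variation distance.
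\item The \emph{view} of an algorithm consists of its input, coins, queries, answers, and output. All algorithms use finitely many coins, and their computation is unrestricted.
\item Constants in $O(\cdot)$ and degrees of polynomial bounds depend only on the set of levels $\cL$ defined below (in Theorem~\ref{th:trees}, only on $K$).
\item For $K\ge2$ and $\rho\in[0,1]$ we put
\[
\Phi_K(\rho)=\max\bigl\{\,1-(K-1)(1-\rho),\ (\rho/2K)^{K+1}\bigr\}.
\]
This function is increasing, convex, $K$-Lipschitz, and at most $\rho$.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

\begin{definition}
A \emph{set of levels} is a finite set $\cL\subset\mathbb{N}^r\setminus\{0\}$ that contains the unit vectors and, together with each vector, all nonzero vectors below it. Its \emph{degree} $k$ is the largest sum of coordinates of a level. For $\ell\in\cL$ let $\cS_\ell$ be disjoint finite sets of strings with $|\cS_\ell|\ge p$. The \emph{generic group} is given by independent uniformly random injections $\sigma_\ell:\F_p\to\cS_\ell$. Strings in their images are \emph{valid}. For $a,b\in\F_p$, the oracle answers the queries
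\[
(\ell,a)\mapsto\sigma_\ell(a),\qquad
(a,b,\sigma_\ell(x),\sigma_\ell(y))\mapsto\sigma_\ell(ax+by),\qquad
(\sigma_\ell(x),\sigma_{\ell'}(y))\mapsto\sigma_{\ell+\ell'}(xy),
\]
the last one provided that $\ell+\ell'\in\cL$. It returns $\bot$ if some argument is an invalid string.
\end{definition}

We do not assume that valid strings are rare. When they are not, an algorithm can hash into the group and obtain elements whose logarithms nobody knows. If the oracle offers only addition in place of linear combinations, the cost of our attack grows by a factor $O(\log p)$.

\begin{definition}
A \emph{$K$-party $n$-query NIKE protocol} works as follows. A randomized setup algorithm publishes a string $pp$. In the \emph{first phase}, party $i$ computes a public message $m_i$ from $pp$ and its private coins. In the \emph{second phase}, it computes a key from its own view and $m_1,\ldots,m_K$. Each of these $2K+1$ algorithms makes at most $n\ge1$ queries. The \emph{agreement} is the probability that all $K$ keys are equal.
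\end{definition}

\begin{example}\label{e:dh}
The set $\cL=\{1\}$ gives Shoup's generic group. The sets $\{1,2\}$ and $\{(1,0),(0,1),(1,1)\}$ give symmetric and asymmetric pairings. For $\cL=\{1,\ldots,k\}$, let each of $k+1$ parties publish $\sigma_1(x_i)$ for a random $x_i$. Every party can compute $\sigma_k(x_1\cdots x_{k+1})$. An eavesdropper can only evaluate polynomials of degree at most $k$ in the $x_i$, and by the standard argument of~\cite{shoup} she needs $p^{\Omega(1)}$ queries to find this key. These are the protocols of~\cite{dh,joux,bs}.
\end{example}

We describe queries by polynomials. Take a variable $X_s$ of multidegree $\ell$ for each $s\in\cS_\ell$, and variables $G_1,\ldots,G_r$ whose multidegrees are the unit vectors. An \emph{expression} of level $\ell\in\cL$ is a homogeneous polynomial of multidegree $\ell$ over $\F_p$. Its level is always recorded, even if the polynomial is zero, and we only compare expressions of the same level. Each monomial of an expression contains at most $k$ variables $X_s$. The value of an expression is obtained by substituting $1$ for each $G_i$ and the preimage of $s$ for each $X_s$. We use three \emph{derived queries}:
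\begin{itemize}
\item $\Valid(s)$ tells whether $s$ is valid; we say that $s$ is \emph{submitted};
\item $\Lab(f)$ returns the encoding of the value of $f$;
\item $\Zero(f)$ tells whether the value of $f$ is zero.
\end{itemize}
All strings in $f$ must have been submitted and found valid. An original query amounts to at most two $\Valid$ queries and one $\Lab$ query. Conversely, a derived query involving $t$ strings costs $O((t+1)^k)$ original queries.

An algorithm is \emph{normal} if it never submits a string that was returned to it as an answer before being submitted. Every algorithm can be made normal at no cost: it replaces such a string by the expression that produced it. We assume that each phase of each party is normal.

\begin{definition}
A \emph{state} is a triple $\Sigma=(N,N^+,I)$. Here $N$ is a set of strings, $N^+\subset N$ is the subset of those declared valid, and $I$ is an ideal generated by expressions that involve no strings outside $N^+$. We require that $X_s-X_t\notin I$ for distinct $s,t\in N^+$ of the same level. The \emph{symbolic oracle} keeps a state and acts as follows.
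\begin{itemize}
\item $\Valid(s)$: if $s\in\cS_\ell\setminus N$, add $s$ to $N$, and with probability $p/|\cS_\ell|$ also to $N^+$. Tell whether $s\in N^+$.
\item $\Zero(f)$: tell whether $f\in I$.
\item $\Lab(f)$: if $f-X_s\in I$ for some $s\in N^+$, return $s$. Otherwise choose a uniform $s\notin N$ of the level of $f$, add it to $N$ and $N^+$, add the generator $X_s-f$ to $I$, and return $s$.
\end{itemize}
\end{definition}

\begin{lemma}\label{l:symbolic}
For an algorithm with at most $P$ derived queries, the views obtained with the generic group and with the symbolic oracle started from the empty state are at distance $O(P^2/p)$.
\end{lemma}

For algorithms that do not communicate, the symbolic oracle behaves like a table of independent random values.

\begin{definition}
A state $\Sigma$ has two kinds of \emph{coordinates}. Each string $s\in\cS_\ell\setminus N$ is a coordinate, and its value is a bit equal to $1$ with probability $p/|\cS_\ell|$. Each class modulo $I$ of expressions of level $\ell$ that contains no variable $X_s$ is a coordinate, and its value is uniform in $\cS_\ell$. All values are independent.

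The \emph{static oracle} of $\Sigma$ never changes the state. It answers $\Valid(s)$ from the state if $s\in N$, and otherwise reads the coordinate $s$. It answers $\Lab(f)$ by $s$ if $f-X_s\in I$, and otherwise reads the class of $f$. It answers $\Zero(f)$ by testing whether $f\in I$.
\end{definition}

\begin{lemma}\label{l:static}
Let $|N|\le P$, and let several normal algorithms that do not communicate make at most $P$ derived queries in total. Their joint views with the static oracle of $\Sigma$ and with the symbolic oracle started from $\Sigma$ are at distance $O(P^2/p)$. Moreover, with the static oracle, the probability that some value read by an algorithm equals some submitted string is $O(P^2/p)$.
\end{lemma}

\noindent Both lemmas are proved in the appendices.

\smallskip

Suppose that $\Sigma^*=(N^*,N^{*+},I^*)$ is reached by queries from $\Sigma_0=(N_0,N_0^+,I_0)$. Its new strings are either \emph{free} (added by $\Valid$) or \emph{created} (added by $\Lab$). Unfolding the definitions, we write every created $s$ as an expression $\varphi^*X_s$ whose strings are valid and are either free or in $N_0$. Then $I^*$ is generated by $I_0$ and the differences $X_s-\varphi^*X_s$. We call a state of this form an \emph{extension} of $\Sigma_0$. We regard $\varphi^*$ as a substitution on all polynomials that fixes the remaining variables.

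Several states containing $\Sigma_0$ are \emph{compatible} if no two of them share a string outside $N_0$ and their \emph{union} (unite the sets and add the ideals) is a state. The substitutions of compatible extensions commute, because each of them fixes all variables used by the others. Their product is the substitution of the union, which is again an extension. If a state with ideal $I$ is compatible with an extension $\Sigma^*$, then for every polynomial $h$
\begin{equation}\label{eq:subst}
\varphi^*h-h\in I^*,\qquad\text{and}\qquad h\in I+I^*\iff\varphi^*h\in I .
\end{equation}
Indeed, $\varphi^*$ fixes the generators of $I$ and maps $I^*$ into $I_0\subset I$.

\section{From mixing properties to the absence of a common secret}\label{s:mixing}

\subsection{Mixing as degeneracy of boxes}

Let $K=k+2$, and fix a state $\Sigma_0$. Consider pairs $U_i=(\Sigma_i,f_i)$, where $\Sigma_i$ is an extension of $\Sigma_0$ with ideal $I_i$ and substitution $\varphi_i$, and $f_i$ is an expression. One should think of $\Sigma_i$ as the secret of party $i$ and of $f_i$ as one of its queries. We call $(U_1,\ldots,U_K)$ a \emph{collision} if the $\Sigma_i$ are compatible and the $f_i$ have the same level and are congruent modulo $I_1+\cdots+I_K$.

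Given also $U'_2,\ldots,U'_K$, we form a \emph{box}. It has one \emph{corner} for each $D\subset\{2,\ldots,K\}$, obtained by replacing $U_j$ with $U'_j$ for all $j\in D$.

\begin{lemma}\label{l:box}
If all corners of a box are collisions, then $f_1$ is congruent modulo $I_1+\cdots+I_K$ to the expression
\begin{equation}\label{eq:g}
g=\sum_{\emptyset\ne D\subset\{2,\ldots,K\}}(-1)^{|D|+1}\Bigl(\prod_{j\in D}\varphi'_j\Bigr)f'_{\min D},
\end{equation}
which depends only on $U'_2,\ldots,U'_K$.
\end{lemma}

\begin{proof}
Any two extensions with different indices occur together in some corner. Hence their new strings are disjoint and their substitutions commute. A monomial of $f_1$ involves at most $k=K-2$ strings. So for some $j\in\{2,\ldots,K\}$ it involves no new string of $\Sigma_j$ or $\Sigma'_j$, and the linear operator $\varphi_j-\varphi'_j$ annihilates it. Therefore
\[
\varphi_1\prod_{j=2}^K(\varphi_j-\varphi'_j)\,f_1=0 .
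\]
Let $\varphi^D=\prod_{j\notin D}\varphi_j\prod_{j\in D}\varphi'_j$ be the substitution of the corner $D$. Expanding the product gives
\[
\varphi^\emptyset f_1=\sum_{D\ne\emptyset}(-1)^{|D|+1}\varphi^Df_1 .
\]
Since the corner $D$ is a collision, \eqref{eq:subst} shows that $\varphi^Df_1-\varphi^Df'_{\min D}\in I_0$. Finally, every unprimed $\varphi_j$ acts as the identity modulo $I_1+\cdots+I_K$. Deleting these operators from both sides gives the claim.
\end{proof}

For three parties in an ordinary group, the lemma says that the common value $v$ of the queries satisfies $v(A,B,C)=v(A,B',C)+v(A,B,C')-v(A,B',C')$. Each term on the right can be computed by a primed party.

The next lemma is the usual Cauchy--Schwarz count of boxes in a dense hypergraph, cf.~\cite{erdos}.

\begin{lemma}\label{l:count}
Let $U_1,\ldots,U_K$ be independent random variables, and let $U'_2,\ldots,U'_K$ be independent copies of $U_2,\ldots,U_K$. If $\Pr[(U_1,\ldots,U_K)\in\cG]\ge\gamma$, then all corners belong to $\cG$ with probability at least $\gamma^{2^{K-1}}$.
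\end{lemma}

\begin{proof}
Duplicate the variables one at a time. Given all the other variables, the current event and its version with $U'_j$ in place of $U_j$ are independent and equally likely. By Jensen's inequality, the probability that both hold is at least the square of the probability of one.
\end{proof}

\subsection{Mixing as the absence of popular coordinates}

Let $\omega$ be a finite family of independent random variables, called coordinates. A decision tree reads coordinates adaptively, possibly using private coins. We start with a simple coupling.

\begin{lemma}\label{l:couple}
Run several decision trees either on a common $\omega$ or on independent copies of $\omega$. The event that two of them read the same coordinate has the same probability in both experiments. The experiments can be coupled so that all views coincide outside this event.
\end{lemma}

\begin{proof}
Run the trees in turn and sample values when they are read. The experiments are identical until a tree asks for a coordinate that an earlier tree has read.
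\end{proof}

We call a coordinate \emph{$\theta$-popular} for the trees $T_1,\ldots,T_K$ if each of them reads it with probability at least $\theta$.

\begin{theorem}\label{th:trees}
For $K\ge2$, $q\ge1$ and $0<\zeta\le1/2$ there is $\theta\ge(\zeta/q)^{O(1)}$, $\theta\le1$, with the following property. Let $T_1,\ldots,T_K$ be decision trees of depth at most $q$ whose outputs on a common $\omega$ are all equal with probability $\rho$. If no coordinate is $\theta$-popular, then for an independent copy $\omega'$
\[
\Pr[T_1(\omega')=T_K(\omega)]\ge\Phi_K(\rho)-\zeta .
\]
\end{theorem}

\begin{proof}
We may assume $\rho>0$. Put $q_1=q$, $\alpha_i=\zeta/(2Kq_i)$, $q_{i+1}=q/\alpha_i$, and $\theta=\alpha_1\cdots\alpha_{K-1}$. Let $\beta=\rho/2K$. We construct randomized trees $R_1,\ldots,R_K$, where $R_i$ outputs a guess $y_i$ and a list $\Lambda_i$ of size at most $\beta^{1-i}$.

The tree $R_1$ is $T_1$, with its output as $y_1$ and with $\Lambda_1=\{y_1\}$. The tree $R_{i+1}$ looks for an unread coordinate that is $\alpha_i$-popular for the pair $R_i,T_{i+1}$, conditionally on the values read so far. It reads the first such coordinate, and repeats while one exists. Let $h$ be its final history. It obtains $y_{i+1}$ as the guess of $R_i$ on $h$ completed with privately sampled values. It sets
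\[
\Lambda_{i+1}=\{y:\Pr[T_{i+1}=y\mid h]\ge\beta^i\}.
\]

\emph{Observation 1: $R_K$ reads nothing.} Conditioning on the history at the moment when $R_{i+1}$ decides to read $z$, we get
\[
\alpha_i\Pr[R_{i+1}\text{ reads }z]\le\min\bigl\{\Pr[R_i\text{ reads }z],\ \Pr[T_{i+1}\text{ reads }z]\bigr\}.
\]
Hence $R_i$ reads at most $q_i$ coordinates on average, and by induction
\[
\theta\Pr[R_K\text{ reads }z]\le\min_j\Pr[T_j\text{ reads }z].
\]
If $R_K$ had a first query, it would make this query with probability $1$, and that coordinate would be $\theta$-popular.

\emph{Observation 2: $R_i$ and $T_{i+1}$ are almost independent given $h$.} For an unread $z$, let $a_z$ and $b_z$ be the probabilities, given $h$, that these two trees read $z$. One of them is below $\alpha_i$, so $a_zb_z\le\alpha_i(a_z+b_z)$. By Lemma~\ref{l:couple}, the joint distribution of the outputs given $h$ is within $\sum_za_zb_z$ of the product of its marginals. On average over $h$, this is at most $\alpha_i(q_i+q)\le\zeta/K$.

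\smallskip

Observation~2 gives
\[
\Pr[y_{i+1}\ne T_{i+1}]\le\Pr[y_i\ne T_{i+1}]+\zeta/K\le\Pr[y_i\ne T_i]+(1-\rho)+\zeta/K .
\]
Every $y_i$ is distributed as the output of $T_1$, and $y_K$ is independent of $\omega$ by Observation~1. This proves the bound $1-(K-1)(1-\rho)-\zeta$.

Observation~2 also gives
\[
\Pr[T_{i+1}\in\Lambda_i\setminus\Lambda_{i+1}]\le\beta^{1-i}\beta^i+\zeta/K=\beta+\zeta/K.
\]
So with probability at least $\rho/2-\zeta$ all trees output the same element of $\Lambda_K$. By Observation~1 this list is fixed. The Cauchy--Schwarz inequality now yields
\[
\Pr[T_1(\omega')=T_K(\omega)]\ge\sum_{y\in\Lambda_K}\Pr[T_1=\cdots=T_K=y]^2\ge\beta^{K-1}(\rho^2/4-\zeta)\ge\beta^{K+1}-\zeta.\qedhere
\]
\end{proof}

\section{Learning the public part of a state}\label{s:learn}

Suppose that the symbolic oracle starts from a known state $\Sigma_0$. A known randomized algorithm makes at most $3n$ derived queries and publishes a message. A \emph{$(\delta,\delta')$-learner} sees the message and then queries the same oracle, whose current state $\Sigma=(N,N^+,I)$ is hidden from her.

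She keeps a set $Y\subset N$ of strings whose validity she knows, initially $Y=N_0$. A \emph{$Y$-expression} is an expression that involves only valid strings of $Y$. She repeatedly applies the first applicable rule below. All probabilities are conditional on her current view.
\begin{enumerate}
\item[(R1)] If a $Y$-expression $f$ satisfies $\delta'\le\Pr[f\in I]<1$, ask $\Zero(f)$.
\item[(R2)] If a string $s\notin Y$ satisfies $\Pr[s\in N]\ge\delta$, ask $\Valid(s)$ and add $s$ to $Y$.
\item[(R3)] If a $Y$-expression $f$ satisfies $\Pr[f-X_s\in I\text{ for some }s\in N\setminus Y]\ge\delta$, ask $\Lab(f)$ and add the answer to $Y$.
\end{enumerate}
She \emph{settles} when no rule applies. She aborts if she needs more than $L=\lceil3n/(\delta\zeta)\rceil$ steps of types (R2) and (R3), or more than $|\cL|(|N_0|+L+1)^k/(\delta'\zeta)$ steps of type (R1). It will be important that $L$ depends neither on $\delta'$ nor on $\Sigma_0$.

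\begin{lemma}\label{l:settle}
The learner settles with probability at least $1-2\zeta$.
\end{lemma}

\begin{proof}
The set $N\setminus Y$ starts with at most $3n$ strings and never grows. Each step (R2) or (R3) shrinks it with conditional probability at least $\delta$. So there are at most $3n/\delta$ such steps on average.

Each step (R1) finds an element of $I$ with conditional probability at least $\delta'$. This element is outside the linear span of those found earlier, because that span lies in $I$ with probability $1$. The $Y$-expressions span a space of dimension at most $|\cL|(|N_0|+L+1)^k$, which bounds the number of successful steps. Markov's inequality applied to both counts completes the proof.
\end{proof}

A settled view defines the \emph{public state} $\Sigma_\pub=(Y,Y\cap N^+,J)$, where $J$ is generated by the $Y$-expressions that belong to $I$ with probability $1$. Note that $I_0\subset J\subset I$. We show that an outsider cannot tell $\Sigma$ from $\Sigma_\pub$, even in the presence of another extension that he knows completely.

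\begin{lemma}\label{l:hide}
Fix a settled view, and let $\Sigma$ have its conditional distribution. Fix an extension $\Sigma^*$ of $\Sigma_0$ compatible with $\Sigma_\pub$, with $|Y\cup N^*|\le W$. Let $B$ be an algorithm independent of $\Sigma$ that submits at most $Q$ strings outside $Y\cup N^*$ and makes at most $Q$ queries $\Lab$ and at most $Z$ queries $\Zero$.

Run $B$ with the static oracle of $\Sigma_\pub\cup\Sigma^*$, independently of $\Sigma$. This run can be coupled with a run on the static oracle of $\Sigma\cup\Sigma^*$ so that
\[
\Pr[\Sigma\text{ and }\Sigma^*\text{ are compatible and the two views differ}]\le2Q\delta+\bigl(Z+Q(W+2Q)\bigr)\delta' .
\]
\end{lemma}

\begin{proof}
Fix the first run. Call an expression a \emph{test} if it is an argument of $\Zero$, or a difference of two arguments of $\Lab$, or has the form $f-X_s$, where $f$ is an argument of $\Lab$ and $s$ is a valid string that was submitted or lies in $Y\cup N^*$. There are at most $Z+Q(W+2Q)$ tests. We sample coordinates when they are first read and use the same samples in both runs. For compatible $\Sigma$ and $\Sigma^*$, the views coincide unless one of the following happens:
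\begin{enumerate}
\item[(a)] a submitted string lies in $N\setminus Y$;
\item[(b)] a test lies in $I+I^*$ but not in $J+I^*$;
\item[(c)] $f-X_s\in I+I^*$ for an argument $f$ of $\Lab$ and some $s\in N\setminus Y$.
\end{enumerate}
Since (R2) does not apply, (a) contributes at most $Q\delta$.

For a test or an argument $h$, write $\varphi^*h=\sum_m m\,h_m$. Here $m$ ranges over monomials in the strings outside $Y$, and each $h_m$ is a $Y$-expression or a constant. This decomposition does not depend on $\Sigma$. If the states are compatible and (a) fails, the strings in these monomials are outside $N$, so they occur in no generator of $I$. By \eqref{eq:subst}, $h\in I+I^*$ then implies $h_m\in I$ for all $m$.

If $h\notin J+I^*$, some fixed $h_m$ is outside $J$. Since (R1) does not apply, this $h_m$ lies in $I$ with probability less than $\delta'$ (a nonzero constant never does). This bounds the contribution of (b).

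In case (c), the same comparison of coefficients shows that the coefficient of $m=1$ in $\varphi^*f$ is congruent to $X_s$ modulo $I$. Since (R3) does not apply, this has probability less than $\delta$ for each $f$.
\end{proof}

\section{Application: an attack on non-interactive key exchange}\label{s:attack}

\begin{theorem}\label{th:main}
Let $\cL$ be a set of levels of degree $k$, and let $K=k+2$. There is a constant $c=c(\cL)$ such that the following holds for every prime $p$, all sets of strings $\cS_\ell$, and every $0<\zeta\le1/2$. For every $K$-party $n$-query NIKE protocol with agreement $\rho$, there is an eavesdropper who sees $pp,m_1,\ldots,m_K$, makes at most $(n/\zeta)^c$ queries to the generic group, and outputs the key of party $K$ with probability at least
\[
\max\bigl\{\,1-(k+1)(1-\rho),\ (\rho/2K)^{K+1}\bigr\}-\zeta .
\]
\end{theorem}

\begin{proof}
It suffices to achieve probability $\Phi_K(\rho)-O(\zeta)$ and then rescale $\zeta$. The eavesdropper, Eve, works in four steps. The real oracle is a fixed function, so in the analysis we may interleave her steps with the honest algorithms in any order consistent with their inputs. We will modify the experiment several times, each time by $O(\zeta)$ in total variation. This changes both the agreement and Eve's success probability by $O(\zeta)$. Eve computes her conditional probabilities in the modified experiments, and gives up if she sees a view that is impossible there.

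\medskip
\noindent\emph{Parameters.} Let $\theta$ be given by Theorem~\ref{th:trees} for $q=3n$. Define, in this order,
\begin{gather*}
\gamma=\frac\zeta2\Bigl(\frac{\theta}{3n}\Bigr)^K,\qquad
\eta=\frac\theta2\,\gamma^{2^{K-1}},\qquad
\tau=\zeta\gamma^{2^K},\qquad
Q=\Bigl\lceil\frac{20Kn^2}{\eta\zeta}\Bigr\rceil,\\
\delta=\frac\tau Q,\qquad
L=\Bigl\lceil\frac{3n}{\delta\zeta}\Bigr\rceil,\qquad
\xi=\frac{\tau\zeta\delta}{L},\qquad
M=\Bigl\lceil\frac{n}{\zeta\xi^2}\Bigr\rceil .
\end{gather*}
After Step~1, the whole experiment will make at most $Q_0=O(nM+L+Q)$ queries $\Lab$ and submit at most $Q_0$ strings besides those learned in Step~1. Put $\delta_0=\zeta/Q_0$. Then all states have at most $W=O(Q_0+n/(\delta_0\zeta))$ strings; we take $W\ge Q_0\ge L,Q$. Put $\delta'=\tau\zeta/W^2$. The number of $\Zero$ queries after Step~1 will be at most $Z=O(W^k/(\delta'\zeta))$. Put $\delta'_0=\zeta/(Z+W^2)$.

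All these numbers and their inverses are polynomially bounded in $n/\zeta$, independently of $p$. So is the total number $P$ of derived queries, and hence the number of Eve's original queries.

If $p$ is at most a fixed polynomial in $n/\zeta$, Eve asks for all $|\cL|p$ encodings. Given the entire oracle, $pp$, and the messages, the coins of the parties are independent. A fresh sample of the key of party~$1$ then equals the key of party $K$ with probability at least $\rho$.

We may therefore assume that $p$ exceeds a sufficiently large polynomial in $n/\zeta$. Then the terms $O(P^2/p)$ stay below every tolerance used in the proof, even after multiplication by polynomial factors, and we omit them. By Lemma~\ref{l:symbolic} we pass to the symbolic oracle.

\medskip
\noindent\emph{Step 1: removing the setup.} Eve runs a $(\delta_0,\delta'_0)$-learner for the setup algorithm, with the empty initial state and the message $pp$. It settles with probability $1-O(\zeta)$.

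Given her view, the rest of the experiment, including all parties, is a single algorithm independent of the hidden state. We make it normal and apply Lemma~\ref{l:static}, then Lemma~\ref{l:hide} with empty $\Sigma^*$, and then Lemma~\ref{l:static} again. At a cost $O(\zeta)$, we may assume that the symbolic oracle continues from the public state, which Eve knows.

\medskip
\noindent\emph{Step 2: removing the likely queries of the first phase.} A \emph{round} is a run of the first phases of all $K$ parties with fresh coins. Eve chooses $t$ uniformly in $\{0,\ldots,M-1\}$ and simulates $t$ rounds. From now on $\Sigma_0$ denotes the resulting state, which she also knows.

\begin{claim}\label{c:light}
With probability $1-O(\zeta)$, no coordinate of $\Sigma_0$ is read in the first phase of any party with probability greater than $\xi$.
\end{claim}

\begin{proof}
By Lemma~\ref{l:static} we may treat the rounds as exchangeable. Consider $M$ rounds and one extra round. The extra round sees at most $3Kn$ strings. So for at most $3Kn$ values of $t$ does round $t+1$ see one of these strings for the first time. Consequently, two further rounds started from $\Sigma_0$ share a string outside $N_0$ with probability at most $3Kn/M$, on average over $\Sigma_0$.

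If $\Sigma_0$ violates the claim, then by Lemmas~\ref{l:static} and~\ref{l:couple} two such rounds read a common coordinate, and hence share a new string, with probability at least $\xi^2$. Thus a violation has probability at most $3Kn/(M\xi^2)=O(\zeta)$.
\end{proof}

We fix a state $\Sigma_0$ with this property.

\medskip
\noindent\emph{Step 3: making the parties independent.} For each $j$, Eve runs a $(\delta,\delta')$-learner for the first phase of party $j$. This learner uses only $pp$, $\Sigma_0$, and $m_j$, and computes probabilities as if nobody else used the oracle after $\Sigma_0$. Let $A_j$ be the first phase of party $j$ followed by its learner, regarded as one normal algorithm.

\begin{claim}\label{c:disjoint}
Run $A_1,\ldots,A_K$ with independent oracles started from $\Sigma_0$. With probability $1-O(\tau\zeta)$, no two of them read the same coordinate of $\Sigma_0$.
\end{claim}

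\begin{proof}
Suppose that two runs read the same class but no common string. Setting the free strings of one run to zero shows that this class contains an $N_0$-expression. So it suffices to consider strings and classes of $N_0$-expressions. Fix such a coordinate $z$. Party $j$ reads it with probability at most $\xi$.

If $z$ is a string, the learner can read it only by (R2). At that moment the party has seen $z$ with conditional probability at least $\delta$. Hence this happens with probability at most $\xi/\delta$.

If $z$ is the class of an $N_0$-expression $h$, the learner can read it only by a step (R3) with $f-h\in I$. At such a step (R1) does not apply, so the conditional probability of $f-h\in I$ is either below $\delta'$ or equal to $1$. Steps of the first kind contribute at most $L\delta'$. At a step of the second kind, with conditional probability at least $\delta$ we have $h-X_s\in I$ for some $s\in N\setminus Y$. Such an $s$ cannot be free, so the party created it by reading $z$. Therefore a step of the second kind occurs with probability at most $\xi/\delta$.

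Each $A_i$ reads at most $3n+L\le2L$ coordinates. By independence, the probability of a common one is $O(L(\xi/\delta+L\delta'))=O(\tau\zeta)$.
\end{proof}

By Lemmas~\ref{l:static} and~\ref{l:couple}, we may replace the joint run by independent runs. These produce extensions $\Sigma_1,\ldots,\Sigma_K$ of $\Sigma_0$ that are compatible with probability $1-O(\tau\zeta)$, and the oracle continues from their union.

Fix the views of all learners, which include the messages. By Lemma~\ref{l:settle} and Markov's inequality, with probability $1-O(\zeta)$ all learners have settled and the conditional probability of incompatibility is at most $\tau$. Assume this from now on, and let $Y$ be the union of the learners' sets.

Let $V_j$ consist of the run of $A_j$ and the coins of party $j$ for the second phase. Let $\mu_j$ be its conditional distribution, and put $\mu=\mu_1\times\cdots\times\mu_K$. By Lemma~\ref{l:static}, we may finish the experiment as follows. Sample $V=(V_1,\ldots,V_K)$ from $\mu$ conditioned on compatibility. Then run the second phases, and the last step of Eve, with the static oracle of $\Sigma_1\cup\cdots\cup\Sigma_K$.

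\medskip
\noindent\emph{Step 4: removing the popular coordinates.} Eve begins by submitting all strings of $Y$. Let $F$ be the set of strings that are returned to her in this step without having been submitted before. A \emph{probe} consists of at most $5Kn$ strings outside $Y\cup F$ and an expression $g$ in these strings and those of $Y$. To execute it, she submits the strings, deletes from $g$ all monomials containing an invalid string, and asks $\Lab$ for the result. Since probes avoid $F$, she is normal.

A probe \emph{succeeds} if it reads a coordinate that Eve has not read before and that party~$1$ reads in its second phase. While some probe succeeds with probability at least $\eta$ given her view, she executes it. There are at most $3n$ successes, so she makes at most $3n/\eta$ probes on average. She aborts if she needs more than $3n/(\eta\zeta)$ probes, which has probability at most $\zeta$. Let $e$ be her final view. She outputs the most likely value of the key of party $K$ given $e$.

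Let $w_i$ be the list of queries, answers, and output of the second phase of party $i$. Put $\kappa_i=\law(w_i\,|\,V_i,e)$, defined arbitrarily on impossible conditions. Let $\mathcal O$ be the event that some string of $F$ belongs to some $\Sigma_j$ or is submitted by some party in the second phase. Define
\[
\Delta(e)=d\bigl(\law(V|e),\mu\bigr)+\sum_{i=1}^K\E\bigl[d\bigl(\law(w_i|V,e),\kappa_i\bigr)\bigm|e\bigr]+\Pr[\mathcal O\mid e].
\]
When $\Delta(e)$ is small, the secrets are still almost independent, and the distribution of each party's run depends essentially on its own secret only.

\begin{claim}\label{c:local}
$\E\,\Delta(e)=O(\tau)$.
\end{claim}

\begin{proof}
Let $j\ne i$, and fix all $V_l$ with $l\ne j$. Eve's probes and the second phase of party $i$ together form an algorithm independent of $V_j$. We apply Lemma~\ref{l:hide} with $\Sigma=\Sigma_j$ and $\Sigma^*=\bigcup_{l\ne j}\Sigma_l$. The error is $O(Q\delta+W^2\delta')=O(\tau)$. Thus $(V,e,w_i)$ is within $O(\tau)$ of a tuple in which $V_j$ has distribution $\mu_j$ and is independent of all other components. In other words, replacing $V_j$ by a fresh sample changes $\law(V,e,w_i)$ by $O(\tau)$.

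Doing this for all $j\ne i$, we see that $\law(V,e,w_i)$ is within $O(\tau)$ of $\law(V_i,e,w_i)\times\prod_{j\ne i}\mu_j$. This bounds the expectation of the second term of $\Delta$. Omitting $w_i$ and resampling all $V_j$ bounds the expectation of the first term.

The set $F$ is determined by $e$ and consists of at most $Q$ strings outside $Y$. As (R2) does not apply to any learner, a sample from $\mu$ independent of $e$ contains one of them with probability at most $KQ\delta$. So the true $V$ contains one with probability $O(\tau)$. If it does not, all strings of $F$ are values of coordinates, and the last statement of Lemma~\ref{l:static} bounds the remaining part of $\Pr[\mathcal O]$.
\end{proof}

Call $e$ \emph{good} if Eve has not aborted and $\Delta(e)\le\gamma^{2^K}$. By Claim~\ref{c:local} and Markov's inequality, $e$ is good with probability $1-O(\zeta)$.

Given $(V,e)$, the coordinates that Eve has not read remain independent, and the second phases are decision trees of depth at most $3n$ on them. Call $(V,e)$ \emph{bad} if one of these coordinates is $\theta$-popular for the $K$ trees.

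\begin{claim}\label{c:popular}
If $e$ is good, then $\Pr[(V,e)\text{ is bad}\mid e]\le\zeta$.
\end{claim}

\begin{proof}
Suppose not. Sample $V$ from $\law(V|e)$. Independently for each $i$, sample $w_i$ from $\law(w_i|V,e)$ and let $u_i$ be its query with a uniform index in $\{1,\ldots,3n\}$ (a dummy if there is no such query). Put $U_i=(V_i,u_i)$. Let $\cG$ be the set of tuples $(U_1,\ldots,U_K)$ such that
\begin{enumerate}
\item[(i)] $V$ is in the support of $\law(V|e)$, and all $u_i$ address the same coordinate $z$, which is unread by Eve and $\theta$-popular given $(V,e)$;
\item[(ii)] no $\Sigma_i$ and no $u_i$ involves a string of $F$.
\end{enumerate}
Condition (i) holds with probability at least $\zeta(\theta/3n)^K=2\gamma$, and (ii) fails with probability at most $K\Delta(e)$.

Now sample $V$ from $\mu$ and each $w_i$ from $\kappa_i$ instead. This changes the distribution by at most $\Delta(e)$ and makes the $U_i$ independent. The probability of $\cG$ is still at least $2\gamma-(K+1)\Delta(e)\ge\gamma$. By Lemma~\ref{l:count} and averaging, we can fix $U'_2,\ldots,U'_K$ so that all corners of the box lie in $\cG$ with probability at least $\gamma^{2^{K-1}}$ over $U_1,\ldots,U_K$.

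These fixed values define a probe. The query $u_1$ belongs to every corner, so all $u'_j$ are of the same type and level. Suppose that all corners lie in $\cG$, and let $z$ be the coordinate of the unprimed corner.

\emph{Case 1: $u'_2=\Valid(s)$.} Then $u_1=\Valid(s)$ and $z=s$. The probe consisting of $s$ and the zero expression reads $z$.

\emph{Case 2: $u'_j=\Lab(f'_j)$ for all $j$.} Every corner is a collision. By Lemma~\ref{l:box}, the expression $g$ in \eqref{eq:g} belongs to the class $z$. Outside $Y$, it involves at most $2n$ strings of each $f'_j$ and at most $3n$ strings of each $\Sigma'_j$. By (ii), none of them is in $F$. So $g$ defines a probe.

This probe reads $z$ whenever party~$1$ does. Indeed, suppose that party~$1$ reads $z$ through an expression $f$. Then $g-f\in I_1+\cdots+I_K$. Setting the variables of all invalid strings to zero changes neither $f$ nor the generators of this ideal. Hence the expression that Eve actually queries still belongs to $z$.

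\smallskip

In both cases we have one fixed probe with the following property. For a set of $V$ of $\mu$-measure at least $\gamma^{2^{K-1}}$, it succeeds with probability at least $\theta$ given $(V,e)$. Given $e$ alone, it therefore succeeds with probability at least $\theta(\gamma^{2^{K-1}}-\Delta(e))\ge\eta$. This is impossible, since Eve has stopped.
\end{proof}

\noindent\emph{Conclusion.} Let $\rho(V,e)$ and $\rho(e)$ be the conditional probabilities of agreement. Fix a good $e$. Sample $V$ from $\law(V|e)$, and then sample $w_1$ and $w_K$ independently from $\law(w_1|V,e)$ and $\law(w_K|V,e)$. By Claim~\ref{c:popular}, Theorem~\ref{th:trees}, and the convexity of $\Phi_K$, the two keys are equal with probability at least
\[
\E\bigl[\Phi_K(\rho(V,e))\bigm|e\bigr]-2\zeta\ \ge\ \Phi_K(\rho(e))-2\zeta .
\]
This pair $(w_1,w_K)$ is within $\Delta(e)$ of the independent pair obtained from $\mu$, $\kappa_1$, and $\kappa_K$. Two independent variables coincide with probability at most the largest probability of a value of the second one. Hence some value of the key of party $K$ has probability at least $\Phi_K(\rho(e))-2\zeta-2\Delta(e)$ given $e$. Averaging over $e$ and using convexity again, we find that Eve succeeds with probability at least $\Phi_K(\rho)-O(\zeta)$.
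\end{proof}

\begin{remark}
A protocol with more than $k+2$ parties reduces to this case: move the first phases of the extra parties into the setup and append their messages to $pp$. Together with Example~\ref{e:dh}, this shows that the largest number of parties for which the generic group with levels $\{1,\ldots,k\}$ supports NIKE with superpolynomial security is exactly $k+1$.
\end{remark}

\begin{remark}
As usual in the generic model, Eve is limited only in the number of queries. The theorem says nothing about protocols that exploit a concrete representation of the group or a hardness assumption unrelated to the oracle. We have not optimized the exponent $c$, and it remains open whether the quadratic bound of~\cite{acms} for Maurer's model also holds for three parties in Shoup's model.
\end{remark}

\appendix

\section{Proof of Lemma~\ref{l:symbolic}}

\begin{proof}
This is the argument of~\cite{shoup}. We may assume $P\le p/2$. Sample the injections $\sigma_\ell$ as they are needed. A newly submitted string is valid with probability $(p-a)/(|\cS_\ell|-b)$ for some $0\le a\le b\le P$, which differs from $p/|\cS_\ell|$ by $O(P/p)$. If it is valid, its preimage is within $O(P/p)$ of uniform. The encoding of a new value is uniform among the unseen strings.

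So, up to a total error $O(P^2/p)$, we may run the symbolic oracle and give independent uniform preimages to its valid free strings. Let $\varphi$ be the substitution of its final state. By \eqref{eq:subst}, $h\in I$ exactly when $\varphi h=0$. The symbolic answers are therefore correct unless $\varphi h$ is a nonzero polynomial with value zero, where $h$ is an argument of $\Zero$ or a difference $X_s-X_t$ of valid strings of the same level.

There are $O(P^2)$ such polynomials, and they do not depend on the chosen preimages. Being homogeneous, they remain nonzero when all $G_i$ are set to $1$. By the Schwartz--Zippel lemma, each vanishes with probability at most $k/p$.
\end{proof}

\section{Proof of Lemma~\ref{l:static}}

\begin{proof}
With the static oracle, say that an \emph{accident} occurs if the value of a class that is read lies in $N$, equals the value of another class that is read, or equals a submitted string. The first two events have probability $O(P^2/p)$.

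For the third, consider the strings submitted by one algorithm. The oracle is static, so we may run this algorithm first. By normality, it never submits a value that it has already read, unless it had submitted that string earlier. So the value in question is sampled after the string was first submitted, and the two coincide with probability at most $1/p$. Summing over all pairs gives $O(P^2/p)$.

In the absence of accidents, no created string is ever submitted, so none occurs in a query. For expressions without created strings, \eqref{eq:subst} shows that congruence modulo the current ideal is the same as congruence modulo the initial ideal. Thus the symbolic oracle gives a fresh bit to each new submitted string and a fresh string to each new class, and repeats its answers otherwise. The static oracle does the same, except that it samples strings with replacement. The two experiments can therefore be coupled until the first accident.
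\end{proof}

\begin{thebibliography}{99}

\bibitem{acms} A.~Afshar, G.~Couteau, M.~Mahmoody, and E.~Sadeghi. Fine-grained non-interactive key-exchange: constructions and lower bounds. In \emph{EUROCRYPT}, 2023.

\bibitem{bm} B.~Barak and M.~Mahmoody-Ghidary. Merkle puzzles are optimal: an $O(n^2)$-query attack on any key exchange from a random oracle. In \emph{CRYPTO}, 2009.

\bibitem{bcs} B.~Bauer, G.~Couteau, and E.~Sadeghi. Fine-grained non-interactive key exchange, revisited. In \emph{CRYPTO}, 2024.

\bibitem{bs} D.~Boneh and A.~Silverberg. Applications of multilinear forms to cryptography. \emph{Contemporary Mathematics}, 324:71--90, 2003.

\bibitem{bz} D.~Boneh and M.~Zhandry. Multiparty key exchange, efficient traitor tracing, and more from indistinguishability obfuscation. In \emph{CRYPTO}, 2014.

\bibitem{crz} G.~Caillat-Grenier, A.~Romashchenko, and R.~Zyavgarov. Common information in well-mixing graphs and applications to information-theoretic cryptography. In \emph{IEEE Information Theory Workshop}, 2024. Extended version on arXiv.

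\bibitem{dh} W.~Diffie and M.~Hellman. New directions in cryptography. \emph{IEEE Transactions on Information Theory}, 22(6):644--654, 1976.

\bibitem{erdos} P.~Erd\H{o}s. On extremal problems of graphs and generalized graphs. \emph{Israel Journal of Mathematics}, 2:183--190, 1964.

\bibitem{gk} P.~G\'acs and J.~K\"orner. Common information is far less than mutual information. \emph{Problems of Control and Information Theory}, 2:149--162, 1973.

\bibitem{ir} R.~Impagliazzo and S.~Rudich. Limits on the provable consequences of one-way permutations. In \emph{STOC}, 1989.

\bibitem{joux} A.~Joux. A one round protocol for tripartite Diffie--Hellman. In \emph{ANTS-IV}, 2000.

\bibitem{maurer} U.~Maurer. Abstract models of computation in cryptography. In \emph{Cryptography and Coding}, 2005.

\bibitem{muchnik} An.~Muchnik. On common information. \emph{Theoretical Computer Science}, 207:319--328, 1998.

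\bibitem{prv} P.~Papakonstantinou, C.~Rackoff, and Y.~Vahlis. How powerful are the DDH hard groups? Cryptology ePrint Archive, 2012.

\bibitem{ps} R.~Pass and a.~shelat. Impossibility of VBB obfuscation with ideal constant-degree graded encodings. In \emph{TCC 2016-A}.

\bibitem{shoup} V.~Shoup. Lower bounds for discrete logarithms and related problems. In \emph{EUROCRYPT}, 1997.

\bibitem{zhandry} M.~Zhandry. To label, or not to label (in generic groups). In \emph{CRYPTO}, 2022.

\end{thebibliography}

\end{document}
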